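# Points of curves over prime fields in large boxes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that sufficiently many independent rational functions of bounded degree over $\mathbb F_p$ lie simultaneously in prescribed intervals of length $p^{1-\theta}$ at only $O(p^\epsilon)$ points. The Weil bound stops at $p^{1/2}$. We give applications to arbitrary sets of size $p^\delta$, to sums of Kloosterman fractions and to the orbits of Möbius maps.

## 1. Introduction

Let $p$ be a prime and write $e_p(z)=e^{2\pi iz/p}$. An *interval of length $H$* is the reduction modulo $p$ of a set $\{a,a+1,\dots,a+\lfloor H\rfloor\}$. A *rational function of degree at most $k$* is a quotient $f=g/h$ of polynomials in $\mathbb F_p[t_1,\dots,t_n]$ of total degree at most $k$, with $h\ne0$. The statement $f(t)\in I$ includes the requirement $h(t)\neq0$, and sums involving $f(t)$ omit the zeros of $h$.

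Given rational functions $f_1,\dots,f_r$ and intervals $I_1,\dots,I_r$, let
$$\mathcal S=\{t\in\mathbb F_p^n:\ f_i(t)\in I_i\ \text{ for }1\le i\le r\}.$$
By a *linear section* we mean a set
$$\{t:\ c_0+c_1f_1(t)+\dots+c_rf_r(t)=0\},\qquad 0\ne(c_0,\dots,c_r)\in\mathbb F_p^{r+1}.$$
We will prove the following covering theorem.

**Theorem 1.1.** *For each $n,k\ge1$ and $0<\theta<1$ there is an integer $s=O(n\theta^{-1}\log(2nk/\theta))$ with the following property. If $f_1,\dots,f_r$ have degree at most $k$ and $I_1,\dots,I_r$ have length $p^{1-\theta}$, then $\mathcal S$ can be covered by*
$$O_{n,k,\theta,r}\big(p^{8s\,r^{-1/s}}\big)$$
*linear sections.*

The point is that $s$ does not depend on $r$. If $n=1$ and $1,f_1,\dots,f_r$ are linearly independent, then each linear section has at most $rk$ points, and we obtain the following.

**Corollary 1.2.** *For each $k\ge1$, $0<\theta<1$ and $\epsilon>0$ there is $r$ with the following property. If $f_1,\dots,f_r\in\mathbb F_p(t)$ have degree at most $k$ and $1,f_1,\dots,f_r$ are linearly independent, then for all intervals $I_i$ of length $p^{1-\theta}$,*
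$$\#\{t\in\mathbb F_p:\ f_1(t)\in I_1,\dots,f_r(t)\in I_r\}\lesssim_{k,\theta,\epsilon}p^\epsilon .$$

A typical example is $f_i(t)=\lambda_i/(t+a_i)$, with arbitrary nonzero $\lambda_i$ and arbitrary distinct $a_i$. Pigeonholing shows that some boxes contain $\gtrsim p^{1-r\theta}$ points, so $r$ must be large when $\theta$ is small.

Corollary 1.2 concerns the problem of bounding the number of points that a curve over $\mathbb F_p$ can have in a box. Completing the sum and applying the bounds of Weil and Bombieri [Bom] gives
$$|\mathcal S|=\frac{|I_1|\cdots|I_r|}{p^{r-1}}+O(p^{1/2}\log^rp),$$
see for example [GSZ]. Once $r\theta>1/2$, imposing further conditions no longer improves this bound. Much work has gone into passing the barrier $p^{1/2}$ for small boxes, see [CS], [CG], [CGOS], [CCGHSZ]. For instance, Cilleruelo and Garaev [CG] proved that a modular hyperbola has at most
$$H^{4/3+o(1)}p^{-1/3}+H^{o(1)}\tag{1}$$
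points in a square of side $H$. This is $p^{o(1)}$ when $H\le p^{1/4}$. For boxes of side larger than $p^{1/2}$, we know of no earlier estimate of the form $p^{1/2-c}$ for the example above, however large $r$ is. Corollary 1.2 reaches every positive exponent, for boxes of any side $p^{1-\theta}$.

The proof lifts the points to $\mathbb Z^r$ and has two parts. In Section 3 we show that any $s$ coordinates of the lifted points satisfy an algebraic relation over $\mathbb Z$ of bounded degree. The relation is an auxiliary polynomial that vanishes to high order modulo $p$. This idea goes back to Stepanov [St] and, in the form used here, to Coppersmith [Co]. Lattices of such polynomials were applied to systems of modular inverses by Boneh, Halevi and Howgrave-Graham [BHH], and by Xu, Sarkar, Hu, Wang and Pan [XSHWP], who reach any fixed proportion of known digits. These algorithms assume heuristically that the polynomials found are independent enough to determine the solution.

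We need no such assumption. Applying the construction to every set of $s$ coordinates places the lifted points on a variety of dimension less than $s$, in a space whose dimension $r$ is as large as we like. In Section 4 we cover the integer points of such a variety by few hyperplanes, using the determinant method of Bombieri and Pila [BP] as developed by Pila and Wilkie [PW].

## 2. Arithmetic consequences

In this section $k\ge1$ and $0<\delta,\theta<1$ are fixed. The letter $\eta$ denotes a number in $(0,1)$ that depends only on $k,\delta,\theta$ and may decrease from one occurrence to the next. Implicit constants also depend only on $k,\delta,\theta$.

Let $\mathcal C\subset\mathbb A^2$ be either a coordinate line, or an elliptic curve $v^2=u^3+\alpha u+\beta$ with $p>3$. Poles of functions on $\mathcal C$ are taken on the projective curve over $\overline{\mathbb F}_p$. All our applications come from the next statement.

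**Proposition 2.1.** *Let $(f_b)_{b\in B}$ be a finite family of rational functions of degree at most $k$, whose denominators do not vanish identically on $\mathcal C$. Assume that each $f_b$ has a pole $\rho_b$ on $\mathcal C$ which is a pole of $f_{b'}$ for at most $k$ indices $b'$. Let $A\subset\mathcal C(\mathbb F_p)$ satisfy $|A|\ge p^\delta$, and let $I$ be an interval of length $p^{1-\theta}$. Then*
$$\#\{(a,b)\in A\times B:\ f_b(a)\in I\}\lesssim|A||B|\min(|A|,|B|)^{-\eta}.$$

*Proof.* Take $s$ from Theorem 1.1 with $n=2$, and fix $r$ with $8sr^{-1/s}\le\delta/2$. Write the left hand side as $\kappa|A||B|$. By Hölder's inequality,
$$\kappa^r\le\frac1{|A||B|^r}\sum_{b_1,\dots,b_r\in B}\#\{a\in A:\ f_{b_i}(a)\in I\text{ for }1\le i\le r\}.\tag{2}$$
Call a tuple *bad* if $\rho_{b_i}$ is a pole of $f_{b_j}$ for some $i\ne j$. There are at most $kr^2|B|^{r-1}$ bad tuples, so they contribute $O(|B|^{-1})$ to (2).

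For any other tuple, each $f_{b_i}$ has a pole that none of the other functions has. Hence $1,f_{b_1},\dots,f_{b_r}$ are linearly independent on $\mathcal C$. After clearing denominators, a linear section is contained in the zero set of a polynomial of degree at most $rk$ that does not vanish identically on $\mathcal C$. By Bézout's theorem it has at most $3rk$ points on $\mathcal C$. Theorem 1.1 now bounds the summand in (2) by $O(p^{\delta/2})=O(|A|^{1/2})$. Thus
$$\kappa^r\lesssim|B|^{-1}+|A|^{-1/2},$$
and we may take $\eta=1/(2r)$. ∎

For a rational function $f(x,y)$ evaluated on arbitrary sets $A,B$, the standard combination of Hölder's inequality and the Weil bound requires one of the sets to have more than $p^{1/2}$ elements. In the next theorem any positive power of $p$ is enough.

**Theorem 2.2.** *Let $f=P/Q\in\mathbb F_p(x,y)$ be in lowest terms and of degree at most $k$. Assume that $Q$ is not of the form $Q_1(x)Q_2(y)$ over $\overline{\mathbb F}_p$. Let $A,B\subset\mathbb F_p$ be nonempty, with $\max(|A|,|B|)\ge p^\delta$. Then for each interval $I$ of length $p^{1-\theta}$,*
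$$\#\{(a,b)\in A\times B:\ f(a,b)\in I\}\lesssim|A||B|\min(|A|,|B|)^{-\eta}.\tag{3}$$

*Proof.* By symmetry we may assume $|A|\ge|B|$. Over $\overline{\mathbb F}_p$, the polynomial $Q$ has an irreducible factor $R$ that involves both variables. Let $E$ be the set of points of $\{R=0\}$ that lie on $\{P=0\}$ or on a line $\{x=\rho\}$ contained in $\{Q=0\}$. Bézout's theorem gives $|E|=O(1)$.

Discard those $b$ for which $Q(\cdot,b)\equiv0$, or $R(\cdot,b)$ is constant, or $b$ is the second coordinate of a point of $E$. There are $O(1)$ such $b$, and they contribute $O(|A|)$ to (3).

For each remaining $b$, let $\rho_b$ be a root of $R(\cdot,b)$. Since $P(\rho_b,b)\ne0$, it is a pole of $f_b=f(\cdot,b)$. Since $Q(\rho_b,\cdot)$ is a nonzero polynomial, $\rho_b$ is a pole of $f_{b'}$ for at most $k$ values of $b'$. Now apply Proposition 2.1. ∎

Some hypothesis on $f$ is needed, as is shown by $f=xy$ and $A=B=\{1,\dots,\lfloor p^{1/4}\rfloor\}$. Taking $f=1/(x+y)$, we see that the set of inverses of an interval of length $p^{1-\theta}$ contains no sumset $A+B$ with $|A|\ge p^\delta$ and $|B|$ larger than a constant.

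We pass to exponential sums by a standard large sieve inequality. Let $\mathcal M=\{m_0+1,\dots,m_0+M\}$ with $M\ge p^\theta$. Then for each $W:\mathbb F_p\to\mathbb C$,
$$\sum_{m\in\mathcal M}\Big|\sum_vW(v)e_p(mv)\Big|^2\lesssim M\,\|W\|_{\ell^1}\max_I\sum_{v\in I}|W(v)|,\tag{4}$$
where $I$ runs over intervals of length $p^{1-\theta}$. To see this, majorize $1_{\mathcal M}(m)$ by $2(1-|m-m_0|/2M)_+$ and expand the square. The Fejér kernel that appears is $O\big(M(1+M\|(v-v')/p\|)^{-2}\big)$, where $\|\cdot\|$ is the distance to $\mathbb Z$. Summing in $v'$ over intervals of length $p/M$ gives (4).

Combining (3) and (4) yields the following.

**Corollary 2.3.** *Let $f,A,B$ be as in Theorem 2.2, and let $\mathcal M$ be a set of $M\ge p^\theta$ consecutive integers. Then for all weights $|w(a,b)|\le1$,*
$$\frac1M\sum_{m\in\mathcal M}\Big|\sum_{a\in A}\sum_{b\in B}w(a,b)\,e_p(mf(a,b))\Big|^2\lesssim(|A||B|)^2\min(|A|,|B|)^{-\eta}.$$

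All three ranges of summation may be arbitrarily small powers of $p$. For progressions we can dispense with the second set.

**Corollary 2.4.** *Let $g\in\mathbb F_p(x)$ have degree at most $k$, and let $J\subset\mathbb F_p$ have $N\ge p^\delta$ elements. Assume one of the following:*

- *$J$ is an arithmetic progression and $g$ is not a polynomial;*
- *$J\subset\mathbb F_p^*$ is a geometric progression, for example a subgroup, and $g\notin\mathbb F_p[x,x^{-1}]$.*

*Let $\mathcal M$ be a set of $M\ge p^\theta$ consecutive integers. Then the following hold.*

*(i) For each interval $I$ of length $p^{1-\theta}$,*
$$\#\{x\in J:\ g(x)\in I\}\lesssim N^{1-\eta}.$$

*(ii) For all weights $|\alpha_m|,|\beta_x|\le1$,*
$$\Big|\sum_{m\in\mathcal M}\sum_{x\in J}\alpha_m\beta_x\,e_p(mg(x))\Big|\lesssim MN^{1-\eta}.$$

*(iii) For all but $O(MN^{-\eta})$ values $m\in\mathcal M$, we have*
$$\#\{x\in J:\ mg(x)\in I\}=\frac{|I|}pN+O(N^{1-\eta})$$
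*simultaneously for all intervals $I\subset\mathbb F_p$.*

*Proof.* In the additive case take $f(x,y)=g(x+y)$, $A=J-J$ and $B=J$. In the multiplicative case take $f(x,y)=g(xy)$, $A=J/J$ and $B=J$. The reduced denominator of $f$ has a factor $x+y-\rho$, respectively $xy-\rho$ with $\rho\ne0$. So Theorem 2.2 applies, with $2k$ in place of $k$. We have $N\le|A|\le2N$, and each element of $J$ equals $a+b$, respectively $ab$, for $N$ pairs $(a,b)$. This proves (i).

Part (ii) follows from (i), (4) and the Cauchy–Schwarz inequality.

For (iii), let $\Delta(m)$ be the discrepancy of the points $mg(x)/p$ modulo $1$, for $x\in J$. The Erdős–Turán inequality gives
$$\Delta(m)\lesssim\frac1p+\frac1N\sum_{h=1}^{p-1}\frac1h\Big|\sum_{x\in J}e_p(mh\,g(x))\Big|.$$
Part (ii) applies to each $hg$, uniformly in $h$. Hence the average of $\Delta(m)$ over $\mathcal M$ is $O(N^{-\eta}\log p)$. Since $N\ge p^\delta$, Markov's inequality gives (iii) with a smaller $\eta$. ∎

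For $g(x)=\lambda/x$, part (ii) is a power saving for bilinear sums of Kloosterman fractions over two intervals of length $p^\delta$ in arbitrary position. Intervals this short are accessible by Karatsuba's method [Ka] when they start near the origin. See Bourgain and Garaev [BG] for related sums over intervals in arbitrary position, where the bilinear estimates require much greater lengths. For subgroups of order $p^\delta$, Bourgain [Bo] obtained cancellation with polynomial phases. Corollary 2.4 concerns phases with a pole away from $0$ and $\infty$.

We turn to the orbits of a Möbius map
$$\psi(x)=\frac{ax+b}{cx+d},\qquad ad\ne bc,\quad c\ne0,$$
acting on $\mathbb P^1(\mathbb F_p)$. Gutierrez and Shparlinski [GS] studied the length of the shortest interval that contains $N$ distinct consecutive iterates. Their exponential sum method requires $N\ge p^{1/2+\epsilon}$. For smaller $N$ they improved on the trivial lower bound $N$ by sum-product methods. Since consecutive iterates lie on a hyperbola, (1) gives the lower bound $p^{1/4-o(1)}N^{3/4}$ for $N\ge p^\delta$. We obtain the optimal exponent throughout this range.

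**Corollary 2.5.** *Let $u_j=\psi^j(u_0)$, and assume that $u_0,\dots,u_{N-1}$ are distinct, with $N\ge p^\delta$. Then for each interval $I$ of length $p^{1-\theta}$,*
$$\#\{0\le j<N:\ u_j\in I\}\lesssim N^{1-\eta}.$$
*In particular, any interval containing all the finite terms among $u_0,\dots,u_{N-1}$ has length $p^{1-o(1)}$.*

*Proof.* We may assume that $p$ is large. The order of $\psi$ is at least $N$. Over $\overline{\mathbb F}_p$ the map $\psi$ is conjugate to a dilation or a translation, so each power of $\psi$ other than the identity has the same fixed points as $\psi$. As $\infty$ is not fixed, the poles $\psi^{-i}(\infty)$ of the functions $f_i=\psi^i$, $0\le i<N$, are distinct.

Let $A=\{u_l:|l|<N\}\setminus\{\infty\}$, so that $N-1\le|A|\le2N$. If $u_j\in I$ and $0\le j<N$, then $f_i(u_{j-i})\in I$ for all $0\le i<N$, apart from at most one $i$ for which $u_{j-i}=\infty$. Different pairs $(j,i)$ give different pairs $(u_{j-i},i)$. Proposition 2.1, with $\delta/2$ in place of $\delta$, bounds the number of these pairs by $O(N^{2-\eta})$. ∎

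Our last application is to elliptic curves. The exponential sum estimates of [KS] for subgroups and of [AS] for arbitrary sets require more than $p^{1/2}$ points.

**Corollary 2.6.** *Let $E$ be an elliptic curve in short Weierstrass form over $\mathbb F_p$, $p>3$, with first coordinate $u$. Let $A,B\subset E(\mathbb F_p)$ be nonempty, with $\max(|A|,|B|)\ge p^\delta$. Then for each interval $I$ of length $p^{1-\theta}$,*
$$\#\{(P,Q)\in A\times B:\ u(P+Q)\in I\}\lesssim|A||B|\min(|A|,|B|)^{-\eta}.$$

*Proof.* Assume $|A|\ge|B|$ and that $p$ is large. Pairs in which $P$ or $Q$ is the origin, or $P=\pm Q$, contribute $O(|A|)$. For all other pairs, $u(P+Q)=f_Q(P)$, where
$$f_Q(u,v)=\Big(\frac{v-v_Q}{u-u_Q}\Big)^2-u-u_Q .$$
This function has degree at most $3$, and its only pole on $E$ is $-Q$. Apply Proposition 2.1, with $\delta/2$ in place of $\delta$. ∎

**Remark 2.7.** We do not obtain cancellation for an individual multiplier $m$ in Corollaries 2.3 and 2.4. In particular, the problem of bounding a single short Kloosterman sum remains open. Nor does Corollary 1.2 cover the curves $(t,t^2,\dots,t^r)$ in arbitrary linear coordinates, since their degrees grow with $r$.

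## 3. An auxiliary polynomial

Fix $n,k,\theta$. From now on, $s$ is the smallest integer such that
$$s\ge\frac6\theta\qquad\text{and}\qquad s\,(ks^2+1)^n\Big(1-\frac\theta4\Big)^s<1.\tag{5}$$
Taking logarithms shows that $s=O(n\theta^{-1}\log(2nk/\theta))$. Set $U=\binom{2s}s$, the number of monomials of degree at most $s$ in $s$ variables.

This section converts congruences between $s$ small integers into an equation over $\mathbb Z$.

**Proposition 3.1.** *Let $p\ge U$, and let $f_1,\dots,f_s$ be rational functions in $n$ variables of degree at most $k$. There is a nonzero polynomial $G\in\mathbb Z[X_1,\dots,X_s]$ of degree at most $s$ with the following property. If $x\in\mathbb Z^s\cap[0,p^{1-\theta}]^s$ and*
$$x_i\equiv f_i(t)\pmod p,\qquad1\le i\le s,\tag{6}$$
*for some $t\in\mathbb F_p^n$ at which no denominator vanishes, then $G(x)=0$.*

*Proof.* Lift the numerator and denominator of $f_i$ to polynomials $g_i,h_i\in\mathbb Z[t_1,\dots,t_n]$ of degree at most $k$. Put
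$$h=h_1\cdots h_s,\qquad F=(g_1/h_1,\dots,g_s/h_s),\qquad j=\lceil(1-\theta)s\rceil+2.$$
The first condition in (5) gives $j\le(1-\theta/2)s$.

Let $G\in\mathbb Z[X_1,\dots,X_s]$ have degree at most $s$. For each multi-index $\alpha$, the divided derivative $G^{[\alpha]}=\partial^\alpha G/\alpha!$ has integer coefficients. Thus
$$R_\alpha(G)=h^s\cdot G^{[\alpha]}(F)$$
is a polynomial in $\mathbb Z[t_1,\dots,t_n]$ of degree at most $ks^2$, and it depends linearly on $G$. We will choose $G$ so that
$$\text{all coefficients of }R_\alpha(G)\text{ are divisible by }p^j,\quad\text{for each }|\alpha|<j.\tag{7}$$
This is a system of at most
$$L=\binom{s+j}s(ks^2+1)^n$$
homogeneous linear congruences modulo $p^j$ in the $U$ coefficients of $G$. Since $j<s$,
$$\frac1U\binom{s+j}s=\prod_{i=1}^s\frac{j+i}{s+i}\le\Big(\frac{j+s}{2s}\Big)^s\le\Big(1-\frac\theta4\Big)^s.$$
So the second condition in (5) gives $jL<U$.

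There are $p^U>p^{jL}$ polynomials with coefficients in $\{0,\dots,p-1\}$. Two of them give the same residues for all the linear forms in (7). Their difference is a nonzero $G$ that satisfies (7) and whose coefficients have absolute value less than $p$.

Now let $x$ and $t$ satisfy (6), and lift $t$ to $\mathbb Z^n$. Then $h(t)$ is a unit in $\mathbb Z_p$, and $x=F(t)+pz$ for some $z\in\mathbb Z_p^s$. By Taylor's formula,
$$G(x)=\sum_\alpha p^{|\alpha|}z^\alpha\,G^{[\alpha]}(F(t)).$$
The terms with $|\alpha|\ge j$ lie in $p^j\mathbb Z_p$. So do the terms with $|\alpha|<j$, by (7). Hence $p^j$ divides the integer $G(x)$. On the other hand,
$$|G(x)|\le U(p-1)\,p^{(1-\theta)s}<p^{(1-\theta)s+2}\le p^j.$$
It follows that $G(x)=0$. ∎

## 4. Integer points on varieties of small dimension

The purpose of this section is to show that the integer points of a variety of fixed dimension in $\mathbb R^r$ lie on very few hyperplanes when $r$ is large. The argument is that of [BP] and [PW], applied to linear forms only. We include it in order to record the dependence on $r$.

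We use the algebraic lemma of Yomdin [Y] and Gromov [Gr]. Complete proofs can be found in [Bu] and [PW].

**Theorem 4.1.** *Let $Y\subset[0,1]^r$ be a semialgebraic set of dimension at most $s$, defined by at most $K$ polynomial equations and inequalities of degree at most $K$. For each $b\ge1$, the set $Y$ is covered by the images of $O_{r,s,K,b}(1)$ maps $\phi:(0,1)^s\to\mathbb R^r$ of class $C^b$, whose components have all partial derivatives of order at most $b$ bounded by $1$.*

The number of maps does not depend on the coefficients of the defining polynomials. This matters for us, since the polynomials from Proposition 3.1 vary with $p$.

**Proposition 4.2.** *Let $Z\subset\mathbb R^r$ be an algebraic set of dimension at most $s$, defined by at most $K$ equations of degree at most $K$. For each $H\ge1$, the set $Z\cap\mathbb Z^r\cap[0,H]^r$ can be covered by*
$$O_{r,s,K}\big(H^{8s\,r^{-1/s}}\big)$$
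*hyperplanes $c_0+c_1x_1+\dots+c_rx_r=0$, where $(c_0,\dots,c_r)$ is a primitive integer vector.*

*Proof.* Implicit constants in this proof may depend on $r,s,K$. Let
$$b=\Big\lfloor\Big(\frac{r+1}2\Big)^{1/s}\Big\rfloor,$$
so that $b\ge1$, $b^s\le(r+1)/2$ and $b\ge r^{1/s}/4$. Apply Theorem 4.1 to $Y=(H^{-1}Z)\cap[0,1]^r$.

Fix one of the resulting maps $\phi$. Partition $(0,1)^s$ into $O(\rho^{-s})$ cubes of side at most
$$\rho=cH^{-2/b},$$
where $c>0$ is a small constant to be chosen. There are
$$O(H^{2s/b})=O\big(H^{8s\,r^{-1/s}}\big)$$
cubes. So it suffices to show that for each cube $Q$, the integer points of $H\phi(Q)$ lie on one hyperplane of the required form.

Expand the vector $(1,\phi(y))\in\mathbb R^{r+1}$ to order $b-1$ about a point of $Q$. The Taylor polynomial has at most $b^s$ coefficients. They span a subspace $V$ with $\dim V\le(r+1)/2$. For each $y\in Q$, the vector $(1,\phi(y))$ has norm $O(1)$ and lies within $O(\rho^b)$ of $V$.

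Take $y_0,\dots,y_r\in Q$, and write the vectors $(1,\phi(y_i))$ in an orthonormal basis adapted to $V\oplus V^\perp$. At least $(r+1)/2$ columns of the resulting matrix have entries $O(\rho^b)$, and the other entries are $O(1)$. Therefore
$$\big|\det(1,H\phi(y_i))_{0\le i\le r}\big|\lesssim H^r\rho^{b(r+1)/2}=c^{b(r+1)/2}H^{-1}.$$
If $c$ is small enough, this determinant has absolute value less than $1$. When all the points $H\phi(y_i)$ are integral, it is an integer, and so it vanishes.

Thus the vectors $(1,x)$, with $x\in H\phi(Q)\cap\mathbb Z^r$, span a proper subspace of $\mathbb Q^{r+1}$. A primitive integer vector orthogonal to this subspace gives the hyperplane. ∎

## 5. The proof of Theorem 1.1

Let $s$ be defined by (5). If $p<U$, then $\mathcal S$ is covered by the $p=O(1)$ linear sections $\{f_1=c\}$. So assume $p\ge U$.

Subtracting a constant from $f_i$ preserves both the degree bound and the collection of linear sections. We may therefore assume that each $I_i$ is the reduction of $\mathbb Z\cap[0,H]$, where $H=p^{1-\theta}$. For $t\in\mathcal S$, let $x(t)\in\mathbb Z^r\cap[0,H]^r$ be the point with $x_i(t)\equiv f_i(t)\pmod p$.

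For each $T\subset\{1,\dots,r\}$ with $|T|=s$, apply Proposition 3.1 to the functions $(f_i)_{i\in T}$. This gives a nonzero polynomial $G_T$ of degree at most $s$ in the variables $(X_i)_{i\in T}$ that vanishes at $x(t)$ for every $t\in\mathcal S$. Let $Z_{\mathbb C}\subset\mathbb C^r$ be the common zero set of all the $G_T$. If $r<s$, this is all of $\mathbb C^r$.

We claim that $\dim Z_{\mathbb C}<s$. The function field of an irreducible component is generated by the coordinates, so it has a transcendence basis consisting of coordinates. If the component had dimension at least $s$, then some $s$ coordinates, indexed by a set $T$, would be algebraically independent on it. This contradicts the equation $G_T=0$.

Hence $Z=Z_{\mathbb C}\cap\mathbb R^r$ has dimension less than $s$. It is defined by $\binom rs$ equations of degree at most $s$, and it contains all the points $x(t)$. By Proposition 4.2, these points lie on
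$$O_{r,s}\big(p^{8s\,r^{-1/s}}\big)$$
hyperplanes with primitive integer coefficient vectors $(c_0,\dots,c_r)$. A primitive vector is nonzero modulo $p$. If $x(t)$ lies on the corresponding hyperplane, then
$$c_0+c_1f_1(t)+\dots+c_rf_r(t)=0\quad\text{in }\mathbb F_p.$$
So each hyperplane gives a linear section, and these sections cover $\mathcal S$. ∎
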